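\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\, \mathrm{d}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\ww}{\langle w\rangle}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\fin}{f_{\mathrm{in}}}

\numberwithin{equation}{section}

\title[The Euler limit far from equilibrium]{The compressible Euler limit of the Boltzmann equation for initial data far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the hard-sphere Boltzmann equation on the three-dimensional torus at small Knudsen number. The initial datum may be any nonnegative function that is smooth in space, decays like $|v|^{-8}$, and has positive mass density. We show that the solution exists on every compact time interval on which the corresponding compressible Euler flow is smooth, that it converges to this flow, and that the expansion of Hilbert and Grad is valid to all orders. Earlier results require the datum to be close to a local Maxwellian. The proof uses a self-generating Gaussian upper bound that is uniform in the Knudsen number.
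\end{abstract}

\maketitle

\section{Introduction}

The Boltzmann equation governs the phase space density $f(t,x,v)\geq 0$ of a dilute gas. For $(t,x,v)\in [0,T]\times\T^3\times\R^3$ and a Knudsen number $\eps>0$, it reads
\begin{equation}\label{e:main}
\partial_t f + v\cdot\nabla_x f = \frac 1\eps Q(f,f), \qquad f(0,x,v) = \fin(x,v).
\end{equation}
We work with hard spheres, and write the collision operator in the symmetric form $Q(g,h) = Q^+(g,h) - \frac12(g\nu_h + h\nu_g)$, where
\[
Q^+(g,h) = \frac1{4\pi}\int_{\R^3}\int_{\mathbb S^2}|v-v_*|\,g(v_*')h(v')\dd\sigma\dd v_*, \qquad \nu_g(v) = \int_{\R^3}|v-w|g(w)\dd w,
\]
and $v',v_*' = \frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Collisions conserve the moments $\int\psi f\dd v$, with $\psi(v) = (1,v,|v|^2/2)$, and $Q(f,f)$ vanishes on the Maxwellians
\begin{equation}\label{e:M}
M = \rho\,(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}.
\end{equation}
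As $\eps\to0$, one expects $f$ to approach a Maxwellian whose parameters solve the compressible Euler equations, with the moments of $\fin$ as initial data:
\begin{equation}\label{e:euler}
\partial_t\int_{\R^3}\psi M\dd v + \nabla_x\cdot\int_{\R^3} v\,\psi M\dd v = 0, \qquad \int_{\R^3}\psi\,(M(0)-\fin)\dd v = 0.
\end{equation}
In the formal theory of Hilbert \cite{hilbert} and Grad \cite{grad}, the gas first relaxes to local equilibrium during an initial layer of duration $O(\eps)$, and follows \eqref{e:euler} afterwards. To our knowledge, this picture has been justified only when $\fin$ is already close to a local Maxwellian. For a general datum, the local theory does not even provide a solution beyond times of order $\eps$. The purpose of this article is to remove the closeness assumption.

Our hypotheses are that $\fin\geq0$ and, for every multi-index $\alpha$,
\begin{equation}\label{e:data}
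|\partial_x^\alpha \fin(x,v)|\leq C_\alpha\vv^{-8}, \qquad \min_{x\in\T^3}\int_{\R^3}\fin(x,v)\dd v>0,
\end{equation}
where $\vv = (1+|v|^2)^{1/2}$. There is no smallness condition, no pointwise lower bound, and no regularity in $v$. For example, $\fin$ may consist of two counter-streaming beams, $a_1(x)1_{B_1}(v)+a_2(x)1_{B_2}(v)$, with $B_1,B_2$ any two balls and $a_1,a_2>0$ smooth. Under \eqref{e:data}, the system \eqref{e:euler} has a smooth solution for some time. Throughout, we fix \emph{any} $T<\infty$ such that $(\rho,u,\theta)$ is smooth on $[0,T]\times\T^3$ with $\rho,\theta>0$, and $M(t,x,v)$ denotes the Maxwellian \eqref{e:M} of this flow.

By a solution of \eqref{e:main} we mean a nonnegative function, with $\vv^8f$ bounded, that satisfies the equation integrated along characteristics. Our first result gives existence and convergence:

\begin{theorem}\label{t:main}
Let $\fin$ satisfy \eqref{e:data}. There are $\eps_0,C,\lambda,a>0$ such that for $0<\eps\leq\eps_0$, equation \eqref{e:main} has a unique solution $f^\eps$ on $[0,T]$, and for all $t\in[0,T]$,
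\[
|f^\eps-M|\leq C\left(\eps+e^{-\lambda t/\eps}\right)\vv^{-8}, \qquad \left|\int_{\R^3}\psi\,(f^\eps-M)\dd v\right|\leq C\eps.
\]
In addition,
\[
f^\eps(t,x,v)\leq C\vv^{-8}\exp\left(-a\min\{|v|^2,\,t|v|/\eps\}\right).
\]
If $\fin$ is bounded by a Gaussian, then $f^\eps\leq Ce^{-a|v|^2}$ on all of $[0,T]$.
\end{theorem}

The convergence is the first case of a complete asymptotic expansion:

\begin{theorem}\label{t:expansion}
In the setting of Theorem \ref{t:main}, there are functions $F_j(t,x,v)$ and $G_j(\tau,x,v)$, independent of $\eps$, with $F_0=M$, $|F_j|\leq C_j\vv^{-8}$, and $|G_j|\leq C_je^{-\lambda\tau}\vv^{-8}$, such that for every $n\geq0$,
\[
\Big|f^\eps(t,x,v)-\sum_{j=0}^n\eps^j\big(F_j(t,x,v)+G_j(t/\eps,x,v)\big)\Big|\leq C_n\eps^{n+1}\vv^{-8}, \quad t\in[0,T].
\]
\end{theorem}

Here the $F_j$ form a Hilbert expansion, and $M(0)+G_0$ solves the spatially homogeneous equation with datum $\fin(x,\cdot)$.

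The Gaussian bound connects these results to particle dynamics. Deng, Hani, and Ma \cite[Theorem 1]{dhm} proved the following. Suppose $\fin$ has total mass one, and both $|\nabla_x\fin|$ and the solution of \eqref{e:main} on $[0,T]$ are bounded by a Gaussian in $v$. Then the one-particle correlation function of the grand canonical hard-sphere gas with initial profile $\fin$ converges in $L^1$ to that solution, in the Boltzmann--Grad limit with Knudsen number $\eps$. With Theorem \ref{t:main}, this gives:

\begin{corollary}
Let $\fin$ satisfy \eqref{e:data}, have total mass one, and be bounded, together with $|\nabla_x \fin|$, by a Gaussian. Let $f^{\eps,r}$ be the one-particle correlation function for spheres of diameter $r$. Then for $0<t\leq T$,
\[
\lim_{\eps\to0}\,\limsup_{r\to0}\,\|f^{\eps,r}(t)-M(t)\|_{L^1_{x,v}} = 0.
\]
\end{corollary}

The strategy comes from Snelson's work on the Landau equation \cite{snelson}. He showed by a barrier argument that hard potentials generate Gaussian decay from a few coarse bounds on the solution, and then removed a provisional bound by proving that it improves itself. Coarse bounds of this kind do not change when $t$ and $x$ are rescaled together, so the decay they generate is uniform in $\eps$. We prove such an estimate for hard spheres (Theorem \ref{t:gaussian}). It supplies the high velocity moments needed to control the entropy of $f^\eps$ relative to an accurate approximate solution. The entropy estimate, in turn, improves the coarse bounds we started from. We say nothing about times after the Euler flow becomes singular.

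\subsection{Related work}

The Euler limit was first proved by Nishida \cite{nishida}, for analytic data near a global Maxwellian, and Ukai--Asano \cite{ukaiasano} described the initial layer in the same setting. Caflisch \cite{caflisch} constructed solutions near any smooth Euler flow, for data prepared according to the Hilbert expansion. Guo--Jang--Jiang \cite{gjj} revisited this construction with a method that allows nonnegative solutions, under a restriction on the oscillation of the temperature. No such restriction is needed here. The closest result to ours is due to Lachowicz \cite{lachowicz}, who combined the Hilbert expansion with Grad's initial layer and reached the full Euler time interval, for data sufficiently close to a local Maxwellian. More recent work treats one-dimensional flows with shocks, for perturbative data \cite{ckk,gasdyn}.

Far from equilibrium, classical solutions are known mainly under symmetry or near-symmetry assumptions. Weakly inhomogeneous data were treated by Arkeryd--Esposito--Pulvirenti \cite{aep} and Gualdani--Mischler--Mouhot \cite{gmm}. There, the hydrodynamic fields are almost constant. Zhu \cite{zhu} recently proved global well-posedness for large data in one space variable, with bounds that are not uniform in $\eps$. For conditional results in three dimensions, see \cite{ims,ghs,hjklp}.

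Several of our tools are borrowed. Weighted pointwise estimates for hard spheres go back to Carleman \cite{carleman}, and Maxwellian barriers to Gamba--Panferov--Villani \cite{gpv}. Lemma \ref{l:gain} is a bilinear variant of the comparison of gain and loss in \cite[Lemma 4.1]{zhu}. The passage from integral to pointwise bounds in Lemma \ref{l:stability}(b) follows Guo \cite{guo}. The relative entropy method is due to Yau \cite{yau}; see \cite{saintraymond} for its use in kinetic theory, and Tabary \cite{tabary} for entropy relative to a non-Maxwellian solution of the Landau equation. We also use two theorems on relaxation to equilibrium, from \cite{mouhot} and \cite{gmm}, which are stated in Section \ref{s:approx}.

\subsection{Notation}

For $k\in\R$, let $X_k$ be the space of functions of $v$ with $\|g\|_k := \operatorname{ess\,sup}\vv^k|g|<\infty$. When $g$ also depends on $x$ and no point $x$ is specified, $\|g\|_k$ includes the supremum in $x$. Pointwise inequalities are meant almost everywhere. We set
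\[
[g] := \|g\|_0+\int_{\R^3}\vv^2|g|\dd v,
\]
and note that $[g]\lesssim\|g\|_6$ and $|\nu_g|\leq[g]\vv$. Here $A\lesssim B$ means $A\leq CB$ with an absolute constant. No constant depends on $\eps$.

Most of the time we use the fast variable $\tau=t/\eps$, in which \eqref{e:main} becomes
\begin{equation}\label{e:fast}
\D f = Q(f,f), \qquad \D := \partial_\tau+\eps v\cdot\nabla_x.
\end{equation}
In Sections \ref{s:prelim} and \ref{s:gaussian} we allow $0\leq\eps\leq1$, so the homogeneous equation is included.

\section{Preliminaries}\label{s:prelim}

This section contains the pointwise estimates on the collision operator and their first consequences. We will often use the following comparison principle, which is proved by integrating along characteristics. If $\mu\geq0$, and $A,B\geq0$ depend only on $v$, then
\begin{equation}\label{e:comparison}
\D y+\mu y\leq\mu A+B \quad\Longrightarrow\quad y(\tau,x,v)\leq\max\Big\{\sup_{\T^3}y(0,\cdot,v),A\Big\}+B\tau.
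\end{equation}

The gain term is symmetric in its two arguments, and has Carleman's representation \cite{carleman}
\begin{equation}\label{e:carleman}
Q^+(g,h)(v) = \frac1\pi\int_{\R^3}\frac{g(w)}{|v-w|}\int_{\Sigma_{v,w}}h(z)\dd z\dd w,
\end{equation}
where $\Sigma_{v,w}$ is the plane through $v$ orthogonal to $v-w$. Splitting the integral at $|v-w|^3=\|g\|_{L^1_v}/\|g\|_0$ shows that, for $g,h\geq0$,
\begin{equation}\label{e:potential}
\int_{\R^3}\frac{g(w)}{|v-w|}\dd w\lesssim\|g\|_0^{1/3}\|g\|_{L^1_v}^{2/3}, \qquad\text{and so}\qquad Q^+(g,h)\lesssim\|h\|_7\|g\|_0^{1/3}\|g\|_{L^1_v}^{2/3}.
\end{equation}
For large $v$, the gain is a definite fraction of the loss:

\begin{lemma}\label{l:gain}
Let $k,l\in\{7,8\}$ and $g,h\geq0$. Then
\[
Q^+(g,h)\leq\tfrac9{20}\nu_g\|h\|_k\vv^{-k}+\tfrac9{20}\nu_h\|g\|_l\vv^{-l}+\|h\|_k\vv^{2-k}\Lambda_g(v),
\]
where $\Lambda_g$ satisfies both $\Lambda_g\lesssim\|g\|_7\vv^{-5}$ and $\Lambda_g\lesssim[g]\vv^{-4/3}$.
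\end{lemma}

\begin{proof}
Fix $v$ and let $\eta=1/200$. Write $g=g^<+g^>$, where $g^<$ is the restriction of $g$ to $\{\ww\leq\eta\vv\}$, and split $h$ in the same way. Then
\[
Q^+(g,h)\leq Q^+(g^<,h)+Q^+(h^<,g)+Q^+(g^>,h^>).
\]
If $\ww\leq\eta\vv$ and $z\in\Sigma_{v,w}$, we have $|z-w|^2=|z-v|^2+|v-w|^2$ and $|v-w|\geq(1-\eta)\vv$. It follows that $\langle z\rangle\geq|z-w|-|w|\geq\frac{1-2\eta}{1-\eta}|z-w|$. Therefore
\[
\frac1{\pi|v-w|}\int_{\Sigma_{v,w}}\langle z\rangle^{-k}\dd z\leq\frac2{k-2}\Big(\frac{1-\eta}{1-2\eta}\Big)^k|v-w|^{1-k}\leq\frac{2(1-2\eta)^{-k}}{k-2}\,|v-w|\vv^{-k}.
\]
The last constant is less than $9/20$. By \eqref{e:carleman}, this bounds $Q^+(g^<,h)$, and the same argument applies to $Q^+(h^<,g)$.

The integral of $h^>$ over any plane is $\lesssim\|h\|_k\vv^{2-k}$. So we may take for $\Lambda_g$ a multiple of $\|g^>\|_0^{1/3}\|g^>\|_{L^1_v}^{2/3}$. The first bound on $\Lambda_g$ follows from $\|g^>\|_0\lesssim\|g\|_7\vv^{-7}$ and $\|g^>\|_{L^1_v}\lesssim\|g\|_7\vv^{-4}$. The second follows from $\|g^>\|_0\leq[g]$ and $\|g^>\|_{L^1_v}\lesssim[g]\vv^{-2}$.
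\end{proof}

Taking $k=l=8$, we obtain for functions of either sign
\begin{equation}\label{e:bilinear}
\|Q^+(g,h)\|_7+\|g\nu_h\|_7+\|Q(g,h)\|_7\lesssim\|g\|_7\|h\|_8+\|g\|_8\|h\|_7.
\end{equation}
In particular $Q(g,h)$ has zero moments, meaning $\int\psi Q(g,h)\dd v=0$, for all $g,h\in X_8$. The linearization at $g$ is
\[
2Q(g,h)=\K_gh-\nu_gh, \qquad \K_gh:=2Q^+(g,h)-g\nu_h.
\]

\begin{lemma}\label{l:linear}
Suppose that
\begin{equation}\label{e:good}
g\geq0, \qquad \|g\|_8\leq N, \qquad \nu_g\geq c_0\vv.
\end{equation}
Then, for $h\in X_8$ and $\delta>0$, with constants depending on $N$ and $c_0$,
\begin{enumerate}
\item[(a)] $|\K_gh|\leq\big(\frac{19}{20}\|h\|_8+C\|h\|_{L^1_v}\big)\nu_g\vv^{-8}$,
\item[(b)] $\|\K_gh\|_0\leq\delta\|h\|_8+C_\delta\|h\|_{L^1_v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=\int\ww^2|h|\dd w$. By interpolation, $I$ and $\|h\|_0^{1/3}I^{2/3}$ are at most $\delta\|h\|_8+C_\delta\|h\|_{L^1_v}$ for every $\delta>0$. We have $\nu_{|h|}\leq I\vv$, and the proof of Lemma \ref{l:gain} gives $\Lambda_{|h|}\lesssim\|h\|_0^{1/3}I^{2/3}\vv^{-1}$. Applying that lemma to the pair $(|h|,g)$,
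\[
|\K_gh|\leq\tfrac9{10}\nu_g\|h\|_8\vv^{-8}+CN\big(I+\|h\|_0^{1/3}I^{2/3}\big)\vv^{-7},
\]
which proves (a). Part (b) follows from \eqref{e:potential} and the same interpolation.
\end{proof}

\begin{lemma}\label{l:local}
If $\fin\geq0$ and $\|\fin\|_8\leq N$, then \eqref{e:fast} has a unique solution for $0\leq\tau\leq c/N$, where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Given $g\geq0$ with $\sup_\tau\|g\|_8\leq2N$, let $f\geq0$ solve $\D f+\nu_gf=Q^+(g,g)$ with datum $\fin$. Lemma \ref{l:gain} gives $\vv^8Q^+(g,g)\leq\frac95N\nu_g+CN^2$. By \eqref{e:comparison}, $\|f\|_8\leq2N$ for $\tau\leq c/N$. If $\tilde f$ is obtained in the same way from $\tilde g$, and $h=g-\tilde g$, then
\[
(\D+\nu_g)(f-\tilde f)=2Q^+(g,h)-Q^+(h,h)-\nu_h\tilde f.
\]
By Lemma \ref{l:gain} with $k=7$, $l=8$, and by \eqref{e:bilinear}, the right side is bounded by $(\frac9{10}\nu_g+CN)\|h\|_7\vv^{-7}$. Hence $g\mapsto f$ is a contraction for the norm $\sup_\tau\|\cdot\|_7$ when $c$ is small. Uniqueness follows because $N$ can be taken as large as we like.
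\end{proof}

Next, we compare a solution with an approximate solution. The first estimate will be used inside the initial layer, and the second after it.

\begin{lemma}\label{l:stability}
Let $f$ be a solution on $[\tau_0,\tau_1]$ that satisfies \eqref{e:good} at every $(\tau,x)$. Let $\vv^8F$ be bounded, with $\|\D F-Q(F,F)\|_7\leq r$. Put $h=f-F$ and $b=\|h(\tau_0)\|_8+r$. There are $\delta_0,C_*>0$, depending only on $N$ and $c_0$, such that if $\|h\|_7\leq\delta_0$ on $[\tau_0,\tau_1]$, then
\begin{enumerate}
\item[(a)] $\sup_{[\tau_0,\tau_1]}\|h\|_8\leq C_*b\,e^{C_*(\tau_1-\tau_0)}$,
\item[(b)] $\sup_{[\tau_0,\tau_1]}\|h\|_8\leq C_*\big(b+\eps^{-3}\sup_{[\tau_0,\tau_1]}\|h\|_{L^1_{x,v}}\big)$, provided $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\N=\sup\|h\|_8$ and $y(\tau,x)=\|h(\tau,x)\|_{L^1_v}$. We have
\[
\D h+\nu_fh=\K_fh+S, \qquad S=-Q(h,h)-\big(\D F-Q(F,F)\big),
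\]
and $\|S\|_7\leq C\delta_0\N+r$ by \eqref{e:bilinear}. Lemma \ref{l:linear}(a) and \eqref{e:comparison} give $\N\leq(\frac{19}{20}+C\delta_0)\N+Cb+C\sup y$. For small $\delta_0$, this means
\begin{equation}\label{e:Ny}
\N\leq C\big(b+\sup y\big).
\end{equation}
The same holds on each subinterval $[\tau_0,\tau]$. Since $y\lesssim\|h\|_7$ and $\|\D h\|_7\leq C\|h\|_8+r$, Gr\"onwall's inequality yields (a).

For (b), Duhamel's formula gives
\[
y(\tau,x)\leq C(b+\delta_0\N)+\int_0^{\tau-\tau_0}e^{-c_0s}\int_{\R^3}|\K_fh|(\tau-s,x-\eps sv,v)\dd v\dd s.
\]
Let $R\geq1$. Because $|\K_fh|\leq C\N\vv^{-7}$, the region where $s<1/R$ or $|v|>R$ contributes at most $C\N/R$. In the remaining region we use Lemma \ref{l:linear}(b) with $\delta=R^{-4}$, together with the change of variables $v\mapsto x-\eps sv$:
\[
\int_{|v|\leq R}y(\tau-s,x-\eps sv)\dd v\lesssim\big(R^3+(\eps s)^{-3}\big)\|h(\tau-s)\|_{L^1_{x,v}}.
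\]
Altogether, $y\leq Cb+C(\delta_0+R^{-1})\N+C_R\,\eps^{-3}\sup\|h\|_{L^1_{x,v}}$. Insert this in \eqref{e:Ny}, and take $R$ large and $\delta_0$ small.
\end{proof}

\section{Gaussian decay}\label{s:gaussian}

We now show that coarse bounds generate Gaussian decay, up to velocities of order $\tau$. The constants do not depend on $\eps$, on the length of the time interval, or on the bound for $\vv^8f$ that is implicit in the definition of a solution.

\begin{theorem}\label{t:gaussian}
Let $f$ be a solution of \eqref{e:fast} on $[0,\tau_1]$ such that, at every $(\tau,x)$,
\begin{equation}\label{e:coarse}
[f]\leq E_0 \qquad\text{and}\qquad \nu_f\geq c_0\vv.
\end{equation}
There are $N>0$ and $a\in(0,1]$, depending only on $E_0$, $c_0$, and $\|\fin\|_8$, such that
\[
f(\tau,x,v)\leq N\vv^{-8}\exp\left(-a\min\{|v|^2,\tau|v|\}\right).
\]
If $\fin\leq Be^{-\beta|v|^2}$, then $f\leq N\vv^{-8}e^{-a|v|^2}$, with $N$ and $a$ depending also on $B$ and $\beta$.
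\end{theorem}

\begin{proof}
Fix $R>0$. For $a\geq0$, let
\[
\omega=\exp\left(a\min\{|v|^2,\tau|v|,R\}\right), \qquad h=\omega f, \qquad \N(a)=\sup_\tau\|h\|_8.
\]
Since $R$ is finite, $\N$ is a finite, continuous function of $a$. The exponent is a concave increasing function of $|v|^2$ that vanishes at zero, and $|v|^2\leq|v'|^2+|v_*'|^2$. Hence $\omega(v)\leq\omega(v')\omega(v_*')$. Also $\partial_\tau\omega\leq a|v|\omega$, so
\[
\D h+(\nu_f-a|v|)h\leq Q^+(h,h).
\]

Suppose for the moment that
\begin{equation}\label{e:provisional}
[h]\leq2E_0, \qquad \nu_h\leq1.01\,\nu_f, \qquad a\leq0.01\,c_0.
\end{equation}
By Lemma \ref{l:gain}, there is $V$, depending only on $E_0$ and $c_0$, such that for $\vv\geq V$,
\[
\vv^8Q^+(h,h)\leq\big(0.9\,\nu_h+CE_0\vv^{2/3}\big)\N(a)\leq0.95\,\nu_f\,\N(a).
\]
For these velocities, \eqref{e:comparison} gives $\vv^8h\leq\max\{\|\fin\|_8,\frac{95}{99}\N(a)\}$. For $\vv\leq V$, we simply have $\vv^8h\leq2E_0V^8$. Thus \eqref{e:provisional} implies
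\begin{equation}\label{e:improved}
\N(a)\leq N:=\max\{\|\fin\|_8,2E_0V^8\}.
\end{equation}

Condition \eqref{e:provisional} holds when $a=0$, so $\N(0)\leq N$. If $\N(a)\leq2N$, then
\[
0\leq h-f=(1-\omega^{-1})h\leq2Na\vv^{-6}.
\]
So there is $a_0\in(0,1]$, depending only on $N$, $E_0$, and $c_0$, such that for $a\leq a_0$ the bound $\N(a)\leq2N$ implies \eqref{e:provisional}, and therefore improves to \eqref{e:improved}. By continuity, $\N(a_0)\leq N$. Letting $R\to\infty$ proves the first statement.

For the second, use $\omega=\exp(a\min\{|v|^2,R\})$ with $a\leq\beta/2$, and replace $\|\fin\|_8$ by $\|e^{\beta|v|^2/2}\fin\|_8$.
\end{proof}

\section{Approximate solutions}\label{s:approx}

In this section we construct the terms $F_j$ and $G_j$. From now on, constants may depend on $\fin$, $T$, and the Euler flow.

\subsection{The Hilbert expansion}

Let $\mathcal P$ be the class of functions $M\phi$, where $\phi$ is a smooth map from $[0,T]\times\T^3$ into $X_{-q}$ for some $q$. It is closed under $\partial_t+v\cdot\nabla_x$. It is also closed under $Q$, since $M(v')M(v_*')=M(v)M(v_*)$ and $\langle v'\rangle,\langle v_*'\rangle\leq\vv\langle v_*\rangle$. Hilbert's hierarchy is $F_0=M$ and
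\begin{equation}\label{e:outer}
(\partial_t+v\cdot\nabla_x)F_{j-1}=\sum_{i=0}^jQ(F_i,F_{j-i}), \qquad j\geq1.
\end{equation}
The next lemma is classical in substance. For $j=1$, its hypothesis is \eqref{e:euler}.

\begin{lemma}\label{l:hilbert}
Suppose $F_0,\dots,F_{j-1}\in\mathcal P$, and $(\partial_t+v\cdot\nabla_x)F_{j-1}$ has zero moments. For any smooth $U_j^{\mathrm{in}}:\T^3\to\R^5$, there is $F_j\in\mathcal P$ solving \eqref{e:outer}, such that $(\partial_t+v\cdot\nabla_x)F_j$ has zero moments and $\int\psi F_j(0)\dd v=U_j^{\mathrm{in}}$.
\end{lemma}

\begin{proof}
Equation \eqref{e:outer} prescribes $2Q(M,F_j)$ to be a given element of $\mathcal P$ with zero moments. Lemma \ref{l:inverse} in the appendix provides a solution $F_j^\perp\in\mathcal P$ with zero moments. Regard $M$ as a function of $U=\int\psi M\dd v$, and let $A(U)$ be the flux in \eqref{e:euler}. Then $F_j=F_j^\perp+\partial_UM\cdot U_j$ solves \eqref{e:outer} for any $U_j(t,x)$, and has moments $U_j$. The remaining condition reads
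\[
\partial_tU_j+\nabla_x\cdot\big(A'(U)U_j\big)=-\nabla_x\cdot\int_{\R^3}v\,\psi F_j^\perp\dd v.
\]
This is the linearized Euler system. It is symmetrizable hyperbolic with smooth coefficients, so it has a smooth solution on $[0,T]$ with $U_j(0)=U_j^{\mathrm{in}}$.
\end{proof}

\subsection{The initial layer}

Let $M_0=M(0)$. For each $x$, let $g_0(\tau,x,\cdot)$ solve
\[
\partial_\tau g_0=Q(g_0,g_0), \qquad g_0(0)=\fin(x,\cdot).
\]
We use two known results about the standard Maxwellian $\mu$ (with $\rho=\theta=1$ and $u=0$). Both hold with some absolute rate $\lambda_*>0$.
\begin{enumerate}
\item[(R1)] \cite[Theorem 1.2]{mouhot} If a nonnegative datum in $L^2$ has the same moments as $\mu$, then the energy-conserving homogeneous solution satisfies $\|g(\tau)-\mu\|_{L^1_v}\leq Ce^{-\lambda_*\tau}$, where $C$ depends only on a bound for the $L^2$ norm of the datum.
\item[(R2)] \cite[Theorem 4.2]{gmm}, for functions independent of $x$. The operator $2Q(\mu,\cdot)$ generates a semigroup on $L^1(\vv^3\dd v)$, whose norm on functions with zero moments is at most $Ce^{-\lambda_*\tau}$.
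\end{enumerate}
The parameters of $M_0(x)$ range over a compact set. By translation and scaling, both results therefore hold for $M_0(x)$, with constants and a rate (still called $\lambda_*$) that are uniform in $x$.

Decay in $L^1$ can be upgraded to pointwise decay. Suppose $\partial_\tau h=2Q(g,h)+S$, where $g(\tau)$ satisfies \eqref{e:good} and $\|h\|_8$ is locally bounded. If $0<\lambda\leq c_0/100$, then
\begin{equation}\label{e:upgrade}
\sup_\tau e^{\lambda\tau}\|h\|_8\leq C\Big(\|h(0)\|_8+\sup_\tau e^{\lambda\tau}\big(\|h\|_{L^1_v}+\|S\|_7\big)\Big).
\end{equation}
Indeed, $e^{\lambda\tau}h$ is damped at the rate $\nu_g-\lambda\geq0.99\,\nu_g$. So \eqref{e:upgrade} follows from Lemma \ref{l:linear}(a) and \eqref{e:comparison}, applied on bounded intervals.

\begin{lemma}\label{l:homogeneous}
The solution $g_0$ is global and satisfies \eqref{e:good}, with constants independent of $\tau$ and $x$. There is $\lambda_0>0$ such that $G_0:=g_0-M_0$ satisfies $\|G_0(\tau)\|_8\leq Ce^{-\lambda_0\tau}$.
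\end{lemma}

\begin{proof}
Fix $x$ and consider the maximal solution given by Lemma \ref{l:local}. Its mass $\rho$ and its energy are conserved, and its entropy does not increase. Hence no ball of a certain fixed small radius carries more than half of the mass. Together with $\nu_{g_0}\geq\rho|v|-\int|w|g_0\dd w$, this gives $\nu_{g_0}\geq c_0\vv$.

To bound $\|g_0\|_0$, we follow Carleman. The projection of the uniform measure on a sphere onto any line is uniform on an interval. So for a slab $\mathcal S\subset\R^3$ of width $s$, we have $\int_{\mathcal S}Q^+(g_0,g_0)\dd v\leq\rho^2s$, and therefore
\[
\int_{\mathcal S}g_0\dd v\leq\big(C\|\fin\|_8+\rho^2/c_0\big)s.
\]
Thus the integrals of $g_0$ over almost all planes are bounded. By \eqref{e:carleman} and \eqref{e:potential}, $Q^+(g_0,g_0)\leq C\|g_0\|_0^{1/3}$. Now \eqref{e:comparison} gives $\sup\|g_0\|_0\leq C+C\sup\|g_0\|_0^{1/3}$ on compact intervals of existence. It follows that $[g_0]\leq C$. Theorem \ref{t:gaussian} then bounds $\|g_0\|_8$, and the solution is global.

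Finally, $\partial_\tau G_0=2Q(\frac12(g_0+M_0),G_0)$, so (R1) and \eqref{e:upgrade} give the decay.
\end{proof}

Decrease $c_0$ so that $\nu_{M_0}\geq c_0\vv$ as well, and decrease $\lambda_0$ so that $\lambda_0<\min\{\lambda_*,c_0/100\}$. For $0<\lambda\leq\lambda_0$, let $Z_\lambda$ be the Banach space of functions $h(\tau,v)$ on $[0,\infty)\times\R^3$ with norm
\[
\sup_\tau e^{\lambda\tau}\big(\|h\|_8+\|\partial_\tau h\|_7\big).
\]
Let $W_\lambda$ be the Banach space of pairs $(S,h_0)$, with norm $\sup_\tau e^{\lambda\tau}\|S\|_7+\|h_0\|_8$, that satisfy
\begin{equation}\label{e:compatible}
\int_{\R^3}\psi h_0\dd v+\int_0^\infty\int_{\R^3}\psi S\dd v\dd\tau=0.
\end{equation}

\begin{lemma}\label{l:iso}
For each $x$, the operator
\[
\mathcal A_xh=\big(\partial_\tau h-2Q(g_0(x),h),\,h(0)\big)
\]
is an isomorphism from $Z_\lambda$ to $W_\lambda$. The maps $x\mapsto G_0(x)\in Z_\lambda$ and $x\mapsto\mathcal A_x^{-1}$ are smooth.
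\end{lemma}

\begin{proof}
By \eqref{e:bilinear}, $\mathcal A_x$ is bounded, and its range lies in $W_\lambda$ because $Q$ has zero moments.

For any $g$ satisfying \eqref{e:good}, the equation $\partial_\tau h=2Q(g,h)+S$ is uniquely solvable on bounded intervals, with $\|h\|_8$ bounded. To see this, let $y$ solve $\partial_\tau y+\nu_gy=\K_gh$ with $y(0)=0$. On $[0,s]$, Lemma \ref{l:linear}(a) and \eqref{e:bilinear} give
\[
\sup\|y\|_8\leq\tfrac{19}{20}\sup\|h\|_8+C_1\sup\|h\|_7, \qquad \sup\|y\|_7\leq Cs\sup\|h\|_8.
\]
For small $s$, the map $h\mapsto y$ is thus a contraction for the norm $\sup\|\cdot\|_8+2C_1\sup\|\cdot\|_7$, and we can proceed in steps of length $s$. In particular, $\mathcal A_x$ is injective.

Now take $g=M_0(x)$ and $(S,h_0)\in W_\lambda$. By \eqref{e:compatible}, the moments of $h(\tau)$ are $O(e^{-\lambda\tau})$. Since $X_7\subset L^1(\vv^3\dd v)$, (R2) and Duhamel's formula give $\|h\|_{L^1_v}\leq Ce^{-\lambda\tau}$. Then \eqref{e:upgrade} and the equation show $h\in Z_\lambda$. So the operator with $M_0$ in place of $g_0$ is an isomorphism. On $[\tau_*,\infty)$, it differs from the operator with $g_0$ by $h\mapsto(2Q(G_0,h),0)$, whose norm is $O(e^{-\lambda_0\tau_*})$. For large $\tau_*$, we can therefore solve first on $[0,\tau_*]$, where \eqref{e:compatible} is propagated, and then on $[\tau_*,\infty)$ by a Neumann series. Hence $\mathcal A_x$ is onto.

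For smoothness, consider the smooth map
\[
(x,G)\mapsto\big(\partial_\tau G-2Q(M_0(x),G)-Q(G,G),\ G(0)+M_0(x)-\fin(x)\big)
\]
from $\T^3\times Z_\lambda$ to $W_\lambda$. It vanishes at $(x,G_0(x))$, and its derivative in $G$ there is $\mathcal A_x$. The implicit function theorem gives a smooth branch of zeros through this point. The branch coincides with $G_0$, by Lemma \ref{l:stability}(a) with $\eps=0$ and $b=0$. So $G_0$ is smooth in $x$, and hence so are $\mathcal A_x$ and its inverse.
\end{proof}

\subsection{Matching}

In the fast variable, a formal solution $\sum\eps^jg_j$ of \eqref{e:fast} must satisfy
\begin{equation}\label{e:inner}
\partial_\tau g_j+v\cdot\nabla_xg_{j-1}=\sum_{i=0}^jQ(g_i,g_{j-i}), \qquad j\geq1.
\end{equation}
Let $P_j$ be the coefficient of $\eps^j$ in the Taylor expansion of $\sum\eps^iF_i(\eps\tau)$, namely
\[
P_j(\tau)=\sum_{l=0}^j\frac{\tau^l}{l!}\,\partial_t^lF_{j-l}(0).
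\]
By \eqref{e:outer} and the Leibniz rule, the $P_j$ solve \eqref{e:inner}. Note that $P_0=M_0$.

\begin{proposition}\label{p:matching}
There are $F_j\in\mathcal P$ solving \eqref{e:outer}, and smooth maps $G_j:\T^3\to Z_\lambda$ for every $\lambda<\lambda_0$, such that the functions $g_j:=P_j+G_j$ solve \eqref{e:inner}, with $g_j(0)=0$ for $j\geq1$.
\end{proposition}

\begin{proof}
Suppose the terms of order less than $j$ have been constructed. Apply Lemma \ref{l:hilbert} with
\[
U_j^{\mathrm{in}}=-\int_0^\infty\int_{\R^3}\psi\,v\cdot\nabla_xG_{j-1}\dd v\dd\tau.
\]
This determines $F_j$ and $P_j$. Subtracting the equations for $g_j$ and $P_j$, we see that we need $\mathcal A_xG_j=(S_j,-F_j(0))$, where
\[
S_j=-v\cdot\nabla_xG_{j-1}+2Q(G_0,P_j)+\sum_{0<i<j}\big(Q(g_i,g_{j-i})-Q(P_i,P_{j-i})\big).
\]
After expanding, every term contains a factor $G_i$ or $\nabla_xG_i$ with $i<j$, and the other factor grows at most polynomially in $\tau$. So $S_j$ and its $x$-derivatives are $O(e^{-\lambda\tau})$ in $X_7$, for every $\lambda<\lambda_0$. Only the first term has nonzero moments, and $U_j^{\mathrm{in}}$ was chosen so that \eqref{e:compatible} holds. Lemma \ref{l:iso} now provides $G_j$.
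\end{proof}

We fix $\lambda=\lambda_0/2$ for the rest of the paper.

\section{Convergence}

It remains to show that the true solution follows the approximate ones. Lemma \ref{l:stability}(a) allows exponential growth in $\tau$, which is affordable only for $\tau=O(\log(1/\eps))$. For later times we use the relative entropy. Its growth rate is proportional to the deviation of the reference function from local equilibrium, which is $O(\eps)$.

\begin{lemma}\label{l:entropy}
Fix $J\geq1$ and $N,a>0$. For small $\eps$, there is a function $F$ on $0\leq\tau\leq T/\eps$ with
\begin{equation}\label{e:F}
\Big\|F-\sum_{j=0}^J\eps^jF_j(\eps\tau)\Big\|_8+\|\D F-Q(F,F)\|_7\leq C\eps^{J+1}
\end{equation}
and the following property. If $f$ is a solution on $[\tau_1,\tau_2]\subset[0,T/\eps]$ with $f\leq Ne^{-a|v|}$, then
\[
\sup_{[\tau_1,\tau_2]}\|f-F\|_{L^1_{x,v}}^2\leq C\big(\|(f-F)(\tau_1)\|_8+\eps^J\big).
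\]
\end{lemma}

\begin{proof}
Write $\sum_{j\leq J}\eps^jF_j=M(1+\Phi)$. For some $q\geq1$, $\Phi$ and its first derivatives in $(t,x)$ are bounded by $C\eps\vv^q$. Define
\[
F=M\big(1+\Phi\,1_{\{\vv^{2q}\leq1/\eps\}}\big).
\]
Then $\frac12M\leq F\leq\frac32M$ for small $\eps$. The indicator of the discarded region is at most $\eps^{J+1}\vv^{2q(J+1)}$. Using \eqref{e:outer}, we find that for some $p$,
\begin{equation}\label{e:residual}
|F-M(1+\Phi)|+|\mathcal R|\leq C\eps^{J+1}\vv^pM, \qquad \mathcal R:=\D F-Q(F,F).
\end{equation}
This implies \eqref{e:F}.

Let $\mathrm d\pi=\frac1{4\pi}|v-v_*|\dd\sigma\dd v_*\dd v$, and set
\[
\varphi=f/F, \qquad A=f(v)f(v_*), \qquad B=F(v)F(v_*).
\]
Primes denote evaluation at $(v',v_*')$. The entropy dissipation is $D(f)=\frac14\int(A-A')\log(A/A')\dd\pi$. The $H$-theorem, $\frac{\mathrm d}{\mathrm d\tau}\iint f\log f\leq-\int D(f)\dd x$, holds in integrated form for our solutions. (Differentiate the entropy of $f+\kappa e^{-|v|^2}$, which produces an error $O(\kappa|\log\kappa|)$ by \eqref{e:bilinear}, and use Fatou's lemma as $\kappa\to0$.) Consequently, the relative entropy
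\[
H(\tau)=\iint\big(f\log(f/F)-f+F\big)\dd v\dd x
\]
satisfies, again in integrated form,
\[
H'\leq-\int_{\T^3}\Big(D(f)+\int Q(f,f)\log F\dd v+\int(\varphi-1)\big(Q(F,F)+\mathcal R\big)\dd v\Big)\dd x.
\]
All terms other than $D(f)$ converge absolutely. Indeed, $f$ has moments of every order, $B'/B$ is bounded above and below, and $\log F$ and $\D F/F$ grow polynomially.

Let $\Gamma=A/B=\varphi\varphi_*$. From $\log s\geq1-1/s$, we get $A\log(\Gamma/\Gamma')\geq B(\Gamma-\Gamma')$ and $A'\log(\Gamma'/\Gamma)\geq B'(\Gamma'-\Gamma)$. The usual symmetrizations then give
\[
D(f)+\int Q(f,f)\log F\dd v=\frac14\int(A-A')\log\frac\Gamma{\Gamma'}\dd\pi\geq\frac12\int(B-B')\varphi\varphi_*\dd\pi,
\]
while
\[
\int(\varphi-1)Q(F,F)\dd v=\frac12\int(B'-B)(\varphi+\varphi_*-2)\dd\pi.
\]
Since $\int(B'-B)\dd\pi=0$, we arrive at
\begin{equation}\label{e:H}
H'\leq\frac12\iint(B'-B)(\varphi-1)(\varphi_*-1)\dd\pi\dd x-\iint(\varphi-1)\mathcal R\dd v\dd x.
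\end{equation}

The last term is at most $C\eps^{J+1}$, by \eqref{e:residual} and the decay of $f$. For the first, the identity $M'M_*'=MM_*$ implies $|B'-B|\leq C\eps\vv^q\langle v_*\rangle^qB$. So its integrand in $x$ is bounded by
\begin{align*}
C\eps\Big(\int\vv^{q+1}|f-F|\dd v\Big)^2&\leq C\eps\int\vv^{2q+2}(f+F)\dd v\int(\sqrt f-\sqrt F)^2\dd v\\
&\leq C\eps\int\big(f\log(f/F)-f+F\big)\dd v.
\end{align*}
Here the decay of $f$ bounds the moment of order $2q+2$. Thus $H'\leq C\eps H+C\eps^{J+1}$, and since $\tau\leq T/\eps$,
\[
H(\tau)\leq C\big(H(\tau_1)+\eps^J\big).
\]
The same Cauchy--Schwarz argument gives $\|f-F\|_{L^1_{x,v}}^2\leq CH$. Finally,
\[
f\log(f/F)-f+F\leq|f-F|\big(1+\log^+(f/F)\big)\leq C\vv^2|f-F|,
\]
so $H(\tau_1)\leq C\|(f-F)(\tau_1)\|_8$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:expansion}]
\emph{Step 1: Choice of constants.} By Lemma \ref{l:homogeneous} and the smoothness of the Euler flow, there are $E_0,c_0,\delta>0$ with the following property: any function within distance $2\delta$ in $X_7$ of some $g_0(\tau,x,\cdot)$, or of some $M(t,x,\cdot)$, satisfies \eqref{e:coarse}. Let $N$ and $a$ be given by Theorem \ref{t:gaussian}, and let $\delta_0$ and $C_*$ be given by Lemma \ref{l:stability} for this $N$ and $c_0$. We may assume $\delta\leq\delta_0$. None of these constants depends on the order of the expansion.

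Given $n\geq0$, set
\[
m=2n+8, \qquad \tau_1=\frac m\lambda\log\frac1\eps,
\]
and fix an integer $J\geq m(1+C_*/\lambda)$. We take $\eps$ small, so that in particular $1\leq\tau_1<T/\eps$.

The next two steps are continuity arguments for the quantity $\|f-F\|_7$, where $F$ is an approximate solution. This quantity is continuous in $\tau$, because $\|\D(f-F)\|_7$ is locally bounded and the norm is invariant under free transport. As long as \eqref{e:coarse} holds, Theorem \ref{t:gaussian} gives $\|f\|_8\leq N$, and Lemma \ref{l:local} extends $f$ by a fixed amount of time.

\emph{Step 2: The layer.} Let $F^{\mathrm{in}}=\sum_{j\leq J}\eps^jg_j$, so that $F^{\mathrm{in}}(0)=\fin$. Since $\|g_j\|_8+\|\nabla_xg_j\|_8\leq C(1+\tau)^j$, we have on $[0,\tau_1]$, using \eqref{e:inner},
\[
\|F^{\mathrm{in}}-g_0\|_7\leq\delta, \qquad \|\D F^{\mathrm{in}}-Q(F^{\mathrm{in}},F^{\mathrm{in}})\|_7\leq C\eps^{J+1}(1+\tau_1)^{2J}\leq C\eps^J.
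\]
As long as $\tau\leq\tau_1$ and $\|f-F^{\mathrm{in}}\|_7\leq\delta$, condition \eqref{e:coarse} holds, and Lemma \ref{l:stability}(a) gives
\[
\|f-F^{\mathrm{in}}\|_8\leq C\eps^Je^{C_*\tau_1}\leq C\eps^m.
\]
For small $\eps$, this is less than $\delta/2$. So the solution exists, and the estimate holds, on all of $[0,\tau_1]$. By Taylor's theorem, $\sum_{j\leq J}\eps^j(P_j(\tau)-F_j(\eps\tau))$ is $O(\eps^{J+1}(1+\tau_1)^{J+1})$ in $X_8$. Therefore
\begin{equation}\label{e:layer}
\Big\|f(\tau)-\sum_{j=0}^J\eps^j\big(F_j(\eps\tau)+G_j(\tau)\big)\Big\|_8\leq C\eps^m, \qquad 0\leq\tau\leq\tau_1.
\end{equation}

\emph{Step 3: After the layer.} Let $F$ be as in Lemma \ref{l:entropy}, so $\|F-M\|_7\leq\delta$ for small $\eps$. For $\tau\geq\tau_1$, we have $\|G_j(\tau)\|_8\leq C_j\eps^m$. With \eqref{e:layer}, this gives $\|(f-F)(\tau_1)\|_8\leq C\eps^m$.

Suppose $\|f-F\|_7\leq\delta$ on $[\tau_1,\tau_2]$, where $\tau_2\leq T/\eps$. Then \eqref{e:coarse} holds on $[0,\tau_2]$. Since $\tau_1\geq1$, Theorem \ref{t:gaussian} gives $f\leq3Ne^{-a|v|}$ on $[\tau_1,\tau_2]$. Lemma \ref{l:entropy} now implies $\|f-F\|_{L^1_{x,v}}\leq C\eps^{m/2}$, and Lemma \ref{l:stability}(b) yields
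\begin{equation}\label{e:final}
\|f-F\|_8\leq C\eps^{m/2-3}=C\eps^{n+1} \quad\text{on }[\tau_1,\tau_2].
\end{equation}
For small $\eps$, this again improves the assumed bound. So $f$ exists up to $\tau=T/\eps$, and \eqref{e:final} holds with $\tau_2=T/\eps$.

\emph{Step 4: Conclusion.} The case $n=0$ defines $\eps_0$. It gives existence, and it shows that \eqref{e:coarse} holds throughout. The upper bounds in Theorem \ref{t:main} then follow from Theorem \ref{t:gaussian}, and uniqueness from Lemma \ref{l:local}.

For general $n$, combine \eqref{e:layer}, \eqref{e:final}, and \eqref{e:F}, and discard the terms with $j>n$. This proves Theorem \ref{t:expansion} for $\eps$ below a threshold depending on $n$. For the remaining $\eps\leq\eps_0$, it holds after enlarging $C_n$, because $\|f\|_8\leq N$.

Finally, the case $n=0$ reads $\|f^\eps-M-G_0(t/\eps)\|_8\leq C\eps$. Since $G_0$ decays exponentially and has zero moments, the first two estimates of Theorem \ref{t:main} follow.
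\end{proof}

\appendix

\section{The linearized operator on functions of polynomial growth}

Lemma \ref{l:entropy} relies on the Hilbert terms being bounded by $M$ times a polynomial. Here we prove the mapping property that guarantees this. For a Maxwellian $M$, write
\[
L_M\phi:=-2M^{-1}Q(M,M\phi)=\nu_M\phi-K_M\phi,
\]
where
\[
K_M\phi=\frac1{4\pi}\iint|v-v_*|M_*\,(\phi'+\phi_*'-\phi_*)\dd\sigma\dd v_*.
\]
The following facts are classical (see \cite[Chapter 7]{cip}). On $L^2(M\dd v)$, the operator $K_M$ is bounded, and $L_M$ is self-adjoint and nonnegative. It has a spectral gap, and its kernel is spanned by the components of $\psi$. Let $\Pi_M$ be the orthogonal projection onto this kernel.

\begin{lemma}\label{l:inverse}
For $q\geq3$, the operator $L_M+\Pi_M$ is an isomorphism from $X_{-q}$ to $X_{-q-1}$, and its inverse depends smoothly on $(\rho,u,\theta)$. In particular, if $S\in\mathcal P$ has zero moments, then $2Q(M,F)=S$ has a solution $F\in\mathcal P$ with zero moments.
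\end{lemma}

\begin{proof}
The formula for $K_M$ shows that $L_M+\Pi_M$ is a smooth family of bounded operators between these spaces. It is injective, because $X_{-q}\subset L^2(M\dd v)$. It remains to prove that it is onto.

Given $S\in X_{-q-1}$, solve $(L_M+\Pi_M)\phi=S$ in $L^2(M\dd v)$. For $R>0$, we can write
\[
\phi=\chi+\mathcal T\phi, \qquad \chi=\nu_M^{-1}\big(S-\Pi_M\phi+1_{\{|v|\leq R\}}K_M\phi\big), \qquad \mathcal T=1_{\{|v|>R\}}\nu_M^{-1}K_M.
\]
By \eqref{e:carleman} and the Cauchy--Schwarz inequality, $K_M\phi$ is locally bounded. So $\chi\in X_{-q}$.

Since $\nu_M\to\infty$ as $|v|\to\infty$, the norm of $\mathcal T$ on $L^2(M\dd v)$ is less than one for large $R$. The same is true on $X_{-q}$. Indeed, for any unit vector $e$, dominated convergence gives
\[
\lim_{|v|\to\infty}\frac1{4\pi\nu_M\vv^q}\iint|v-v_*|M_*\big(\langle v'\rangle^q+\langle v_*'\rangle^q+\langle v_*\rangle^q\big)\dd\sigma\dd v_*=\frac2{4\pi}\int_{\mathbb S^2}\Big|\frac{e+\sigma}2\Big|^q\dd\sigma=\frac4{q+2}<1.
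\]
Hence the series $\phi=\sum_{j\geq0}\mathcal T^j\chi$ converges in both spaces, and $\phi\in X_{-q}$.

For the last statement, take $F=-M(L_M+\Pi_M)^{-1}(S/M)$.
\end{proof}

\end{document}
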